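\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\skel}{skel}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Simultaneous Embedding of Two Graphs\\ with Fixed Edges in Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  In this paper, we show that {\sc Simultaneous Embedding with Fixed Edges}
  ({\sc SEFE}) can be decided in quadratic time for two arbitrary graphs.
  Bl\"asius and Rutter~\cite{BR16} obtained this running time, by means of
  {\sc Simultaneous PQ-Ordering}, for biconnected graphs whose intersection is
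  connected. The first assumption has since been removed~\cite{FT22,BFR23}, but
  without the second it was open whether the problem can be solved in
  polynomial time. For three graphs it is $\mathcal{NP}$-complete.

  Our main tool is a merging theorem for weak embeddings. If several graphs can
  be drawn in a system of disks and pipes two at a time, then they can be drawn
  all at once, and each may keep the rotation system of any of its own
  drawings. It follows that the bridges of a block of the common graph interact
  only in pairs. This lets us eliminate the cycles of the common graph, and
  with them all constraints on the relative positions of its components.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

When two versions of a network are displayed, the viewer should be able to
recognize the part that they share. For planar graphs this requirement is
formalized by the problem {\sc Simultaneous Embedding with Fixed Edges} ({\sc
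SEFE}). Its input consists of two graphs $G_1$ and $G_2$ with \emph{common
graph} $G=G_1\cap G_2$. The question is whether there are planar drawings of
$G_1$ and $G_2$ that coincide on $G$. An edge that belongs only to $G_1$ may
cross an edge that belongs only to $G_2$.

By a theorem of J\"unger and Schulz~\cite{JS09}, it suffices to find planar
embeddings of $G_1$ and $G_2$ that induce the same embedding of $G$. This
comprises two requirements. The \emph{edge orderings} of $G$ around each vertex
have to agree. So do the \emph{relative positions}, which specify for any two
components of $G$ the face of the first that contains the second. Bl\"asius and
Rutter~\cite{BR16} developed {\sc Simultaneous PQ-Ordering} to deal with edge
orderings. From their algorithm for 2-fixed instances of that problem they
derived that {\sc SEFE} can be solved in quadratic time if $G_1$ and $G_2$ are
biconnected and $G$ is connected. They left open how to handle general
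cutvertices and how to handle a disconnected common graph. The first question
has been answered~\cite{FT22,BFR23}. We answer the second.

We do not encode relative positions as additional constraints. We remove them,
following the scheme of the planarity test of Auslander and
Parter~\cite{AP61}. Let $B$ be a block of $G$. The rest of $G_1\cup G_2$ falls
into \emph{bridges}, each of which has to be drawn in a single face of $B$. For
ordinary planarity, several bridges fit into a face as soon as every two of
them do. For {\sc SEFE} this is far from obvious, since two bridges can force
their edges to alternate around a vertex of $B$ and can thereby restrict each
other's embeddings. We prove that it is true nevertheless. To this end we draw
the parts of $G_1$ and $G_2$ inside a face in two separate disks, and we join
the disks by one pipe for each vertex on the boundary of the face. This leads
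to an auxiliary problem on weak embeddings.

\subsection{Related Work}
\label{sec:related-work}

We discuss the two requirements of {\sc SEFE} in turn, followed by weak
embeddings.

\paragraph{Edge Orderings.}
If $G$ is connected or a forest, only edge orderings matter. For biconnected
$G$ there are linear-time algorithms by Haeupler et al.~\cite{HJL13} and by
Angelini et al.~\cite{ADF12}. The quadratic-time algorithm of Bl\"asius and
Rutter~\cite{BR16} for connected $G$ extends to graphs in which no vertex lies
in three or more non-trivial blocks. Angelini and Da Lozzo~\cite{AD16} reduce
all instances with connected $G$ to {\sc Clustered Planarity}, which Fulek and
T\'oth~\cite{FT22} solve in polynomial time. Bl\"asius, Fink and
Rutter~\cite{BFR23} introduce {\sc Synchronized Planarity} and use it to bring
the running time for connected $G$ down to $O(n^2)$.

\paragraph{Relative Positions.}
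Bl\"asius and Rutter~\cite{BR15} give a linear-time algorithm for the case that
$G$ consists of disjoint cycles. Schaefer~\cite{Sch13} solves in polynomial
time the case that each component of $G$ is biconnected or has maximum
degree~3. Bl\"asius, Karrer and Rutter~\cite{BKR18} extend this to a larger
class, which is defined by bounds on the common edges at cutvertices and at
poles of P-nodes, with running time $O(n^3)$. They also work with bridges in
the union graph and replace components of $G$ that are biconnected by cycles.
This is the closest predecessor of our decomposition. {\sc SEFE} is
$\mathcal{NP}$-complete for three graphs~\cite{GJP06}. For two graphs, Depian
et al.~\cite{DFF26} list its complexity as open in October 2026.

\paragraph{Weak Embeddings.}
A map of a graph to a surface is a weak embedding if an arbitrarily small
perturbation turns it into an embedding. Such maps are studied by means of a
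\emph{derivative}, which goes back to Minc~\cite{Min94} and
Skopenkov~\cite{Sko03}. Cortese et al.~\cite{CDPP09} use similar expansion and
contraction operations for cycles. Fulek and Kyn\v{c}l~\cite{FK18} extend the
derivative to all graphs and prove a Hanani--Tutte theorem that preserves the
rotations of even vertices. Akitaya et al.~\cite{AFT19} recognize weak
embeddings in $O(n\log n)$ time. The operations in Section~\ref{sec:operations}
are a variant of this derivative, and the qualitative part of our merging
theorem is close to the theorem of Fulek and Kyn\v{c}l. We prove it directly,
with a potential that also gives the running time we need.

\subsection{Contribution and Outline}
\label{sec:contribution}

Our main result, Theorem~\ref{thm:main}, is that {\sc SEFE} for two graphs of
total size $n$ can be decided in $O(n^2)$ time, with no assumption on $G_1$,
$G_2$ or $G$. Thus the {\sc SEFE} theorem of~\cite{BR16} holds without either
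of its hypotheses and with the same running time.

Section~\ref{sec:preliminaries} contains notation and known tools. In
Section~\ref{sec:merging} we prove the merging theorem. We apply it in
Section~\ref{sec:sefe}. There we characterize the sets of bridges that fit into
one face (Section~\ref{sec:face}), distribute the bridges of a block over its
faces (Section~\ref{sec:assignment}), and split the instance into one instance
per bridge (Section~\ref{sec:decomposition}). In the end only edge orderings
remain, and for these we call the algorithm of~\cite{BFR23}
(Section~\ref{sec:reduced}). The running time is analyzed in
Section~\ref{sec:time}, where we also observe that it cannot be improved
without improving that algorithm. Section~\ref{sec:conclusion} lists open
problems.

\section{Preliminaries}
\label{sec:preliminaries}

Section~\ref{sec:drawings} fixes our conventions on drawings and bridges.
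Sections~\ref{sec:orders} and~\ref{sec:spqr} describe the faces of a
biconnected graph whose embedding is not yet chosen. Section~\ref{sec:sync}
states the result on {\sc Synchronized Planarity} that we use.

\subsection{Drawings, Instances and Bridges}
\label{sec:drawings}

Drawings are piecewise linear and lie on the oriented sphere, unless we name
another surface. The \emph{rotation} of a vertex is the counterclockwise
circular order of its edges. By a \emph{block} we mean a maximal biconnected
subgraph with at least three vertices. Two vertex sets \emph{avoid} each other
on a cycle $C$ if $C$ can be split at two distinct vertices into two paths, one
containing the first set and the other containing the second.

We identify an instance $I$ of {\sc SEFE} with the simple graph $G_1\cup G_2$,
in which every vertex and edge is marked as common or as \emph{exclusive} to
one of the two graphs. Its size $|I|$ is its number of vertices and edges. A
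pair of drawings as required is a \emph{SEFE}, and $I$ is \emph{positive} if it
has one. The components of $I$ can be treated separately, and subdividing an
edge does not change the answer. We therefore assume that the input is
connected and that no exclusive edge joins two common vertices. We use the
following standard fact, which is a special case of~\cite{JS09}.

\begin{compactenum}
\item[(F)] Suppose that $G$ is a forest, or that $G$ has exactly one cycle $C$
  and both graphs are drawn in the closed disk to the left of $C$. If planar
  drawings of $G_1$ and $G_2$ order the common edges around each vertex in the
  same way, then an orientation-preserving homeomorphism applied to one of them
  turns them into a SEFE.
\end{compactenum}

Let $B$ be a subgraph of $G$. Call two edges of $I$ outside $B$ equivalent if
they are the first and the last edge of a walk in $I$ that has no inner vertex
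in $B$. The subgraph $X$ formed by an equivalence class is a \emph{bridge} of
$B$. Its set of \emph{attachments} is $A(X)=V(X)\cap V(B)$, and we write
$d(X)=\sum_{v\in A(X)}\deg_X(v)$. In a SEFE no edge crosses $B$, so every
bridge lies in a single face of $B$. If $B$ is a block of $G$, then no common
path in a bridge joins two distinct attachments. In particular, no edge of a
bridge then has both ends in $B$.

The next lemma is a slight variation of~\cite[Lemma~2]{BFR23}.

\begin{lemma}
  \label{lem:curve}
  Consider a planar drawing of a multigraph whose vertices are partitioned into
  two sets $S$ and $T$ that both induce forests and are joined by at least one
  edge. There is a simple closed curve that separates $S$ from $T$, crosses
  every edge between $S$ and $T$ once, and meets no other edge.
\end{lemma}
\begin{proof}
  After contracting the forests, the graph is bipartite. If it is disconnected,
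  some face is incident to two components. As this face has an edge on its
  boundary, we can join two components by a new edge between $S$ and $T$. Hence
  we may assume that the graph is connected. Now add a maximal acyclic set of
  edges between vertices of $S$ without creating crossings. The other ends of
  two consecutive edges at a vertex of $T$ share a face, so by maximality they
  lie in the same tree. By connectivity, the added edges form a single tree
  spanning $S$. The boundary of a thin neighborhood of this tree is the desired
  curve.
\end{proof}

\subsection{Orders Along Faces}
\label{sec:orders}

In a biconnected graph, the order in which a given set of vertices appears on a
face does not depend on the embedding. We need to compute this order quickly.

\begin{lemma}
  \label{lem:order}
  Let $B$ be a biconnected planar graph. In $O(|B|^2)$ time we can number its
  vertices and preprocess it such that the following holds. Given a sorted set
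  $A\subseteq V(B)$, we can compute in $O(|A|)$ time a circular order
  $\sigma(A)$ such that, in every embedding of $B$, every facial cycle
  containing $A$ visits $A$ in the order $\sigma(A)$ or its reversal.
\end{lemma}
\begin{proof}
  Compute an $st$-numbering for some edge $st$~\cite{ET76}, direct all edges
  towards the larger number, and tabulate which pairs of vertices are
  \emph{comparable}, that is, joined by a directed path. In every embedding,
  each facial cycle consists of two directed paths from a vertex $a$ to a
  vertex $b$~\cite{TT86}. Inner vertices $x$ and $y$ of different paths are
  incomparable. Indeed, a directed path from $s$ to $a$, a curve through the
  face from $a$ to $b$, a directed path from $b$ to $t$ and the edge $st$ form
  a closed curve that separates $x$ from $y$ and contains no vertex with a
  number strictly between $a$ and $b$.

  Suppose that $A$ lies on this facial cycle. If all consecutive elements of
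  $A$ are comparable, then $A$ lies on one of the two paths, and we return the
  increasing order. Otherwise we have found two incomparable elements $x$ and
  $y$. The elements of $A$ that are incomparable with $x$ are exactly those
  that are inner vertices of the path containing $y$. We return the other
  elements in increasing order, followed by these in decreasing order. The
  procedure does not refer to the embedding, and if $A$ lies on no facial
  cycle, its output does not matter.
\end{proof}

\subsection{SPQR-Trees}
\label{sec:spqr}

We recall the SPQR-tree $\T$ of a biconnected planar graph $B$~\cite{DT96},
omitting Q-nodes. It has linear size and can be computed in linear
time~\cite{GM01}. The skeleton $\skel(\mu)$ of a node $\mu$ is a cycle
(S-node), a bundle of at least three parallel edges (P-node), or a simple
triconnected graph (R-node). A skeleton edge is an edge of $B$ or it is
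\emph{virtual}. Every edge of $\T$ pairs two virtual \emph{twin} edges with the
same ends, and it splits $B$ into two subgraphs, its \emph{sides}, that share
only these ends. For a virtual edge $\eps$ of $\skel(\mu)$ let $B_\eps$ be the
side facing away from $\mu$. For an edge of $B$ let $B_\eps=\eps$. The vertices
of $B_\eps$ other than the ends of $\eps$ are its \emph{inner} vertices.

We subdivide every tree edge that is not incident to a P-node by a node whose
skeleton consists of two parallel virtual edges. These nodes and the P-nodes
are the \emph{bonds}, and their two vertices are their \emph{poles}. The ends
of every virtual edge are now the poles of a bond. Since no two bonds are
adjacent, for every virtual edge $\eps$ of a bond the inner vertices of
$B_\eps$ induce a connected graph.

The embeddings of $B$ correspond to the choices of an embedding for each
skeleton. The faces are obtained as follows. Direct twin edges in the same way,
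and identify the face to the left of each virtual edge with the face to the
right of its twin. The resulting classes are the faces of $B$. The class of a
face $f$ contains at most one face $f_\mu$ of each skeleton $\skel(\mu)$, and
the nodes for which $f_\mu$ exists form a subtree $\T_f$. If $\mu\in\T_f$, the
boundary of $f$ arises from that of $f_\mu$ by replacing each edge $\eps$ with
a path in $B_\eps$. If $\mu\notin\T_f$, it is contained in $B_\eps$ for a
single edge $\eps$ of $\skel(\mu)$.

\subsection{Synchronized Planarity}
\label{sec:sync}

An instance of {\sc Synchronized Planarity} is a loop-free multigraph with two
kinds of constraints, each vertex occurring in at most one of them. A
\emph{P-constraint} is a pair of vertices with a bijection between their
incident edges. It requires their rotations to be opposite under the bijection.
A \emph{Q-constraint} is a set of vertices with a reference rotation for each.
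It requires that all of them have the reference rotation or all of them have
its reversal.

\begin{theorem}[Bl\"asius, Fink and Rutter~\cite{BFR23}]
  \label{thm:sync}
  For an instance of {\sc Synchronized Planarity} with $m$ edges and no
  isolated vertices, one can decide in $O(m^2)$ time whether some planar
  embedding satisfies all constraints.
\end{theorem}

\section{Merging Weak Embeddings}
\label{sec:merging}

A \emph{host} $H$ is a loop-free multigraph with a rotation for each vertex.
Its vertices are called \emph{clusters} and its edges \emph{pipes}. Its
\emph{thickening} is the oriented surface that consists of a disk $D_u$ for
each cluster $u$ and an untwisted band for each pipe, attached to the disks in
the order given by the rotations. A \emph{graph over $H$} is a multigraph
$\Gamma$ whose vertices are assigned to clusters. Each of its edges is either
\emph{local}, with both ends in one cluster, or assigned to a pipe between the
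clusters of its ends. A \emph{realization} of $\Gamma$ is a crossing-free
drawing on the thickening in which vertices and local edges lie inside their
disks, and every other edge runs from the disk of one end once through its band
to the disk of the other end. A realization exists if and only if the map from
$\Gamma$ to $H$ is a weak embedding~\cite{AFT19}.

If there are no local edges, a realization is described by the linear order of
the edges across each band. Such orders induce a circular order of edges on the
boundary of each disk. They describe a realization if and only if no two
vertices $p$ and $q$ \emph{interleave}, that is, have edges that occur on the
boundary in the pattern $p,q,p,q$. The rotation of a vertex is then the order
of its edges on the boundary.

A \emph{family} $\F=(\Gamma_1,\dots,\Gamma_r)$ consists of vertex-disjoint
graphs over one host, its \emph{members}. It is \emph{pairwise realizable} if
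$\Gamma_i\cup\Gamma_j$ has a realization for all $i$ and $j$. It is
\emph{mergeable} if for all realizations $\rho_1,\dots,\rho_r$ of its members
there is a realization of $\Gamma_1\cup\dots\cup\Gamma_r$ in which every vertex
of $\Gamma_i$ has the same rotation as in $\rho_i$. The order across a band of
edges at different vertices may change. Our goal is to show that pairwise
realizable families are mergeable.

Call an operation that turns $\F$ into a family $\F'$ \emph{safe} if $\F'$ is
pairwise realizable whenever $\F$ is, and $\F$ is mergeable whenever $\F'$ is.
We describe three safe operations in Section~\ref{sec:operations}. In
Section~\ref{sec:potential} we show that they decrease a potential unless the
family is simple enough to be treated directly. Section~\ref{sec:algorithm}
combines the two.

\subsection{Normalization, Expansion and Contraction}
\label{sec:operations}

To \emph{normalize} a family, we contract every connected subgraph formed by
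local edges into one vertex. We then delete loops, isolated vertices, and empty
pipes and clusters.

\begin{lemma}
  \label{lem:normalization}
  Normalization is safe.
\end{lemma}
\begin{proof}
  The contractions and deletions can be carried out in any realization, so
  pairwise realizability is preserved. Given $\rho_1,\dots,\rho_r$, normalize
  and merge them. Every contracted vertex has kept its rotation. We can thus
  replace it by a small copy of the drawing of its subgraph in $\rho_i$.
  Subgraphs that became isolated vertices are copied to any free place in their
  disk.
\end{proof}

Let $\F$ be normalized and let $u$ be a cluster. We call the ends of the pipes
at $u$ its \emph{ports}. The \emph{type} $\tau(p)$ of a vertex $p$ in $u$ is
the set of ports used by its edges. We define an auxiliary graph $W_u$. Start
with a wheel whose rim visits the ports in the order of the rotation of $u$,
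with two further vertices between consecutive ports. For each type of size two
that occurs in $u$, add one edge between its two ports, called a \emph{chord}.
For each vertex $p$ with $|\tau(p)|\ge3$, add a \emph{star}, that is, a new
center joined to the ports in $\tau(p)$ by edges called \emph{rays}.

The graph $W_u$ is simple and triconnected, and it remains so if we omit some
chords and stars. No triangle at the hub of the wheel contains two ports.
Hence, if $W_u$ is planar, every subset of the chords and stars has a
combinatorially unique planar drawing in $D_u$ with the ports on the boundary.

\begin{lemma}
  \label{lem:wheel}
  If $\F$ is normalized and pairwise realizable, then every $W_u$ is planar.
\end{lemma}
\begin{proof}
  Place the ports on a circle. Two vertices $p$ and $q$ in $u$ whose types have
  size at least two occur together in some realization, where they do not
  interleave. Thus $\tau(p)$ and $\tau(q)$ lie in two complementary closed arcs
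  of the circle. It follows that their convex hulls are the same segment or
  have disjoint relative interiors. We draw chords and rays as segments, with
  the center of each star in the interior of its convex hull, and we put the
  hub of the wheel outside the circle.
\end{proof}

If all $W_u$ are planar, we define the \emph{expansion} $\F^+$. Its host $H^+$
is obtained by replacing each cluster $u$ with the drawing of its ports, chords
and stars, and then splitting the center of every star into one \emph{dummy}
cluster per ray. The \emph{old} pipes, those of $H$, now form a perfect
matching on the ports. The chords and rays are the \emph{new} pipes. We replace
each vertex $p$ by one copy $p_a$ in every port $a\in\tau(p)$, which inherits
the edges of $p$ that use $a$. If $|\tau(p)|=2$, we join the two copies by a
new edge in the corresponding chord. If $|\tau(p)|\ge3$, we join each copy by a
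new edge in its ray to a new \emph{dummy} vertex. Thus every vertex in a port
has at least one old edge and at most one new edge.

\begin{lemma}
  \label{lem:expansion}
  Expansion is safe.
\end{lemma}
\begin{proof}
  Let $\rho$ be a realization of one member or of the union of two. We
  construct a realization $\rho^+$ of its expansion, keeping the orders in the
  old pipes. Inside $D_u$, retain one edge from each vertex $p$ with
  $|\tau(p)|\ge2$ to each port in $\tau(p)$, and shrink the ends of the bands
  to points. This is a planar drawing of stars and of parallel copies of
  chords. By uniqueness, the copies of each chord are consecutive, and the
  order at each port agrees with $H^+$. We order the new pipes according to
  this drawing.

  Consider two vertices $p_a$ and $q_a$ in a port $a$. If both have a new edge,
  then $p$ and $q$ both have an edge that does not use $a$. As they do not
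  interleave, all edges of $p$ at $a$ lie on one side of all edges of $q$ at
  $a$. The new edges lie in the matching order, so $p_a$ and $q_a$ do not
  interleave. If $q_a$ has no new edge, an interleaving of $p_a$ and $q_a$
  would give one of $p$ and $q$, where an edge of $p$ at another port takes the
  role of the new edge of $p_a$. Hence $\rho^+$ is a realization, and pairwise
  realizability is preserved.

  Given $\rho_1,\dots,\rho_r$, merge $\rho_1^+,\dots,\rho_r^+$. The thickening
  of the part of $H^+$ that replaces $u$ fits into $D_u$. We reunite the dummy
  vertices of each star at its center and contract all new edges. This yields a
  realization of $\Gamma_1\cup\dots\cup\Gamma_r$. If a vertex $p$ has one copy,
  it has the rotation of that copy. Otherwise the rotation of $p_a$, read from
  its new edge, determines the linear order of the edges of $p$ at $a$. In both
  cases $p$ has the same rotation as in the given realization.
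\end{proof}

The \emph{contraction} of $\F^+$ consists of the same graphs over the host
$H'$ that arises from $H^+$ by contracting all old pipes. The old edges become
local. Since $H$ has no loops, a chord joins ports of two different old pipes,
so $H'$ has no loops.

\begin{lemma}
  \label{lem:contraction}
  Contraction is safe.
\end{lemma}
\begin{proof}
  Every realization over $H^+$ is one over $H'$. It therefore suffices to turn
  a realization over $H'$ into one over $H^+$ without changing any rotation.

  Let $D$ be the disk of a contracted pipe with ports $a$ and $b$. On its
  boundary, the new edges of $a$ are consecutive, as are those of $b$. Complete
  $D$ to a sphere. Outside $D$, extend these two groups of edges to new
  vertices $a^*$ and $b^*$, respectively, and add the edge $a^*b^*$. Let $S$
  consist of $a^*$ and the vertices in $a$, and let $T$ consist of $b^*$ and
  the vertices in $b$. Both sets induce forests, because each vertex has at
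  most one new edge. Cut the sphere along the curve from Lemma~\ref{lem:curve}
  and remove a thin neighborhood of the edge $a^*b^*$ including its ends. What
  remains are two disks that contain the vertices of $a$ and of $b$,
  respectively. They meet in an arc that is crossed exactly by the old edges,
  once by each, and the new edges leave them in the same order as before. We
  take them as $D_a$ and $D_b$ and widen the arc to a band.
\end{proof}

\subsection{The Potential and Stationary Families}
\label{sec:potential}

Our potential treats $\Gamma_1$ differently from the other members, so that it
is small if all members but one are small. For a pipe $e$, let $y(e)$ be the
number of edges in $e$ that do not belong to the first member. Let $c(e)=1$ if
$e$ contains an edge of the first member, and $c(e)=2$ otherwise. We set
\[
  \val(e)=
  \begin{cases}
    2y(e)-c(e) & \text{if } y(e)>0,\\
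    0 & \text{if } y(e)=0,
  \end{cases}
\]
and call $e$ \emph{active} if $\val(e)>0$. An inactive pipe contains edges of
at most one member, and a pipe with only one edge is inactive. For a normalized
family with expansion $\F^+$, let $\Phi$ be the total value of the old pipes
and $\Phi'$ that of the new pipes. The family is \emph{stationary} if
$\Phi'=\Phi$.

\begin{lemma}
  \label{lem:potential}
  We have $\Phi'\le\Phi$. If the family is stationary, the active pipes of
  $H^+$ form disjoint cycles, and the following holds.
  \begin{compactenum}[(i)]
  \item Each vertex of $\Gamma_2^+,\dots,\Gamma_r^+$ in a cluster of such a
    cycle has one edge in each of the two active pipes at that cluster, and no
    other edge.
  \item Every other cluster contains vertices of only one member.
  \end{compactenum}
\end{lemma}
\begin{proof}
  Consider a port of an old pipe $e$, and let $g_1,\dots,g_k$ be the chords at
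  this port with $y(g_j)>0$. All other new pipes at the port have value~$0$.
  The edges in these chords end at distinct vertices of the port, each of which
  has an edge in $e$. Hence $\sum_j y(g_j)\le y(e)$ and $c(g_j)\ge c(e)$. For
  $k\ge1$ we obtain
  \[
    \sum_{j=1}^k\val(g_j)\le 2y(e)-k\,c(e)\le\val(e),
  \]
  and equality throughout requires $k=1$ and $y(g_1)=y(e)$. For $k=0$ the sum
  is $0\le\val(e)$. Summing over all ports counts each old pipe and each chord
  twice, which shows $\Phi'\le\Phi$.

  If $\Phi'=\Phi$, we have equality at every port. If $e$ is inactive, then so
  are all new pipes at the port, and its vertices belong to one member since
  they all have an edge in $e$. If $e$ is active, then $g_1$ is the only other
  active pipe at the port, and $y(g_1)=y(e)$ implies~(i). A dummy cluster
  contains one vertex and has no active pipe.
\end{proof}

Let the family be stationary, and let $K$ be one of these cycles, with a fixed
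direction. Its thickening is an annulus. A \emph{piece} is a component of the
subgraph of $\Gamma_1^+$ formed by the vertices in clusters of $K$ and the
edges in pipes of $K$. Every other edge at a vertex of the piece \emph{leaves}
the annulus to the left or to the right, as determined by the rotation of the
cluster. A piece is \emph{two-sided} if edges leave it on both sides.

\begin{lemma}
  \label{lem:stationary}
  Let $\F$ be stationary. If there is a two-sided piece, then $\F^+$ is not
  pairwise realizable. Otherwise $\F^+$ is mergeable.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:potential}(i), some $\Gamma_j^+$ with $j\ge2$ contains a
  cycle that always moves forward along $K$. In any realization this is a
  simple closed curve with non-zero winding number, so it separates the two
  boundaries of the annulus. A two-sided piece, together with its leaving
  edges, connects them. This proves the first claim.

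  Now suppose that no piece is two-sided, and let realizations of the members
  be given. Each inactive pipe contains edges of only one member, and we keep
  their order. For each cycle $K$ we form $r+1$ groups. Group~$1$ consists of
  the pieces with an edge leaving to the left. For $2\le j\le r$, group~$j$ is
  the part of $\Gamma_j^+$ in $K$. Group~$r+1$ consists of the remaining
  pieces. In every pipe of $K$ we sort the edges from left to right by their
  group, keeping the given order within each group.

  All edges leaving to the left belong to group~$1$, and all edges leaving to
  the right belong to group~$r+1$. On the boundary of a disk of $K$ the groups
  therefore appear in the circular order $1,2,\dots,r,r+1,r,\dots,2$, and
  vertices of different groups do not interleave. Within a group, the circular
  order is the same as in the given realization. By
  Lemma~\ref{lem:potential}(ii), nothing has changed in the remaining clusters.
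  We thus have a realization with the given rotations.
\end{proof}

\subsection{The Merging Test}
\label{sec:algorithm}

The \emph{merging test} repeats the following round until it accepts or
rejects.
\begin{compactenum}
\item Normalize the family.
\item If some $W_u$ is not planar, reject. Otherwise compute the expansion.
\item If the family is stationary, reject if there is a two-sided piece and
  accept if there is none.
\item Continue with the contraction of the expansion.
\end{compactenum}

\begin{theorem}
  \label{thm:merging}
  The merging test accepts every pairwise realizable family, and every family
  that it accepts is mergeable. On an input of size $N$ with $m$ non-local
  edges, $m_1$ of which belong to $\Gamma_1$, it takes $O(N+m(m-m_1))$ time.
\end{theorem}
\begin{proof}
  The new pipes of one round are the old pipes of the next. Initially
  $\Phi\le2(m-m_1)$, and by Lemma~\ref{lem:potential} this non-negative integer
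  decreases in every round but the last. Hence there are at most $2(m-m_1)+1$
  rounds. All operations are safe, so Lemmas~\ref{lem:wheel}
  and~\ref{lem:stationary} imply the first sentence of the theorem.

  To bound the sizes, count after each normalization the edge ends at vertices
  other than the dummy vertices created in the preceding round. Initially there
  are $2m$ of them. A vertex $p$ contributes at most $|\tau(p)|\le\deg(p)$ to
  the next count. A dummy vertex contributes nothing, as its type has size one.
  The count thus never increases. Every edge is counted at least once, so each
  normalized family has size $O(m)$. A round consists of computing connected
  components, bucket sorting the types of size two, and embedding the graphs
  $W_u$~\cite{HT74}. Apart from the first normalization, which takes $O(N)$
  time, it therefore takes $O(m)$ time.
\end{proof}

In particular, pairwise realizable families are mergeable. For two graphs that
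each have a realization, the test decides whether their union has one.

\section{Simultaneous Embedding with Fixed Edges}
\label{sec:sefe}

We now return to {\sc SEFE}. We first treat one face of a block of the common
graph, then a whole block, and finally the whole instance.

\subsection{Bridges in a Single Face}
\label{sec:face}

Let $C$ be a cycle that is a block of the common graph, with a fixed direction.
A SEFE is \emph{one-sided} if it lies in the closed disk $\Delta$ to the left
of $C$. If $C$ has only one bridge, every SEFE or its mirror image is
one-sided.

Let $H_C$ be the host with two clusters $u_1$ and $u_2$ and one pipe $e_v$ for
each vertex $v$ of $C$. The pipes are ordered as on $C$ around $u_1$ and in
reverse around $u_2$. Let $X$ be a subgraph of the union of the bridges of $C$.
Its \emph{double} $\Gamma(X)$ is the following graph over $H_C$. For $k=1,2$,
the cluster $u_k$ contains a copy of $(X\cap G_k)-V(C)$, where we write $w^k$
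for the copy of $w$. A common edge $wv$ of $X$ with $v$ on $C$ becomes an edge
$w^1w^2$ in $e_v$. An edge $wv$ with $v$ on $C$ that is exclusive to $G_k$
becomes an edge in $e_v$ from $w^k$ to a new leaf in the other cluster.

Consider planar drawings in $\Delta$ of the two graphs of the instance
$C\cup X$, both having $C$ as boundary. We call them \emph{matched} if they
order the common edges around each vertex of $C$ in the same way.

\begin{lemma}
  \label{lem:double}
  Matched drawings yield a realization of $\Gamma(X)$, and vice versa. In both
  directions, for each vertex $w$ not on $C$, the rotation of $w^1$ is that of
  $w$ in the first drawing, and the rotation of $w^2$ is the reversal of that
  of $w$ in the second.
\end{lemma}
\begin{proof}
  At a vertex $v$ of $C$, each of the drawings orders its edges of $X$
  linearly. The two orders agree on the common edges, so they have a common
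  linear extension. In both drawings, stretch $v$ to a short arc of the
  boundary on which the edges end according to this extension. Use the first
  disk as $D_{u_1}$ and the mirror image of the second as $D_{u_2}$, and join
  corresponding arcs by bands. The new leaves are placed directly behind the
  bands. Conversely, given a realization, remove the bands and the new leaves,
  shrink the ends of the bands to points, and mirror $D_{u_2}$.
\end{proof}

Two bridges $X$ and $Y$ \emph{conflict} if $\Gamma(X)\cup\Gamma(Y)$ has no
realization. Empty pipes are irrelevant, and reversing $C$ mirrors the
thickening. Thus the only information about $C$ that matters here is the
circular order of $A(X)\cup A(Y)$, up to reversal. The following lemma is the
key step.

\begin{lemma}
  \label{lem:face}
  Let the cycle $C$ be a block of the common graph, with bridges
  $X_1,\dots,X_r$ such that each instance $C\cup X_i$ is positive.
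  \begin{compactenum}[(i)]
  \item There is a one-sided SEFE of $C\cup X_1\cup\dots\cup X_r$ if and only
    if no two bridges conflict.
  \item Two bridges whose attachments avoid each other on $C$ do not conflict.
  \end{compactenum}
\end{lemma}
\begin{proof}
  Fix a one-sided SEFE of each $C\cup X_i$. By Lemma~\ref{lem:double} it yields
  a realization of $\Gamma(X_i)$. For~(ii), let $C$ be split at $v$ and $v'$
  into two paths that contain $A(X_i)$ and $A(X_j)$, respectively. Only $e_v$
  and $e_{v'}$ can contain edges of both doubles. In these bands, put the edges
  of each double on the side that faces its path. The two realizations then fit
  side by side into both disks.

  The condition in~(i) is necessary by Lemma~\ref{lem:double}. Assume that no
  two bridges conflict. Merging preserves only rotations, so we first remove
  all common cycles except $C$, then merge, and finally restore what we have
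  removed.

  \emph{Removing the cycles.} Consider the SEFE of $C\cup X_i$ and a block of
  its common graph other than $C$. This block has at most one vertex on $C$.
  Its face containing the outside of $\Delta$ is bounded by a cycle, and the
  other side of this cycle is a closed disk in $\Delta$ that contains the
  block. Two blocks share at most one vertex, so their disks are nested or have
  disjoint interiors. We call the maximal disks \emph{pockets}. Delete all
  vertices and edges of both graphs that are drawn in the interior of a pocket.
  From the boundary cycle $Z$ of each pocket, delete also one edge $e_Z$. If
  $Z$ has a vertex on $C$, choose $e_Z$ incident to it. Then the path
  $P_Z=Z-e_Z$ has no inner vertex on $C$. Let $X_i^\circ$ be what remains of
  $X_i$, and let $I^\circ=C\cup X_1^\circ\cup\dots\cup X_r^\circ$. The only
  common cycle of $I^\circ$ is $C$.

  \emph{Merging.} The remaining drawings yield realizations $\rho_i$ of the
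  graphs $\Gamma(X_i^\circ)$. These graphs are subgraphs of the $\Gamma(X_i)$,
  so they form a pairwise realizable family. By Theorem~\ref{thm:merging} we
  can merge $\rho_1,\dots,\rho_r$. Lemma~\ref{lem:double} then gives matched
  drawings of $I^\circ$ in which every vertex not on $C$ has, in both graphs,
  the same rotation as before. Hence the common edges are ordered in the same
  way around all vertices. By~(F) we obtain a one-sided SEFE of $I^\circ$ with
  these rotations.

  \emph{Restoring the pockets.} The rotations at the inner vertices of $P_Z$
  have been preserved. Therefore no edge of either graph leaves an inner vertex
  of $P_Z$ on the side where the pocket was. We draw $e_Z$ on this side, so
  close to $P_Z$ that it crosses nothing and $Z$ bounds a thin empty disk. The
  paths $P_Z$ are edge-disjoint, so this can be done for all pockets, with
  disks whose interiors are disjoint. Finally, we copy the content of each
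  pocket into its disk by a homeomorphism that respects the vertices and edges
  of $Z$, using the same homeomorphism for both graphs. The result is the
  required SEFE.
\end{proof}

\subsection{Assigning Bridges to Faces}
\label{sec:assignment}

Lemma~\ref{lem:face} leaves us with a problem on a single graph, which we call
{\sc Face Assignment}. Its input consists of a biconnected planar graph $B$,
non-empty sets $A_1,\dots,A_r\subseteq V(B)$, and a list of \emph{conflicting}
pairs $\{i,j\}$. We require that the two sets of a conflicting pair do not
avoid each other on any facial cycle of any embedding of $B$. The question is
whether there are an embedding of $B$ and faces $f_1,\dots,f_r$ such that $A_i$
lies on the boundary of $f_i$, and $f_i\ne f_j$ for all conflicting pairs. Our
solution follows the use of SPQR-trees in~\cite{ADF12,BKR18}, from where we
also take the link graphs below.

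If $A_i$ is contained in the two ends of an edge of $B$, we can choose a face
incident to that edge. On this face $A_i$ avoids every other set. We therefore
discard all such sets. For each remaining set we define a set of nodes $\T_i$
of the SPQR-tree. If $A_i$ consists of the poles of a bond $\mu$, we call it
\emph{polar} and let $\T_i=\{\mu\}$. Otherwise, $\T_i$ contains the nodes $\mu$
such that $A_i$ is not contained in $B_\eps$ for any edge $\eps$ of
$\skel(\mu)$. For $\mu\in\T_i$, a face of $\skel(\mu)$ is \emph{admissible} for
$A_i$ if it is incident to all vertices of $A_i$ in $\skel(\mu)$ and to all
edges $\eps$ for which $B_\eps$ has an inner vertex in $A_i$.

\begin{lemma}
  \label{lem:subtrees}
  Each $\T_i$ is a non-empty subtree. In any embedding, $A_i$ lies on a face
  $f$ if and only if $\T_i\subseteq\T_f$ and $f_\mu$ is admissible for $A_i$
  for all $\mu\in\T_i$. If $\{i,j\}$ is conflicting and $\T_i$ and $\T_j$ are
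  disjoint, then $A_i$ and $A_j$ never lie on the same face.
\end{lemma}
\begin{proof}
  Let $A_i=\{u,v\}$ be polar with $\T_i=\{\mu\}$. All faces of $\skel(\mu)$ are
  admissible, and $\mu\in\T_f$ implies that $A_i$ lies on $f$. Suppose that
  $A_i$ lies on $f$ but $\mu\notin\T_f$. Then the boundary of $f$ is contained
  in one $B_\eps$. It consists of two paths from $u$ to $v$, and both have
  inner vertices since $u$ and $v$ are not adjacent. A curve through $f$ and a
  path from $u$ to $v$ outside $B_\eps$ separate these inner vertices. This is
  impossible, as the inner vertices of $B_\eps$ induce a connected graph.

  If $A_i$ is not polar, it is contained in at most one side of each tree edge.
  Direct the edge towards that side, if there is one. Then $\T_i$ is the set of
  nodes without outgoing edges, which is non-empty. All edges behind a directed
  edge are directed towards it. Hence the path between two nodes of $\T_i$ is
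  undirected, and both ends of an undirected edge belong to $\T_i$. So $\T_i$
  is a subtree whose edges are exactly the undirected ones. If $A_i$ lies on
  $f$, the stated condition follows from the description of faces in
  Section~\ref{sec:spqr}. Conversely, assume the condition and let $v\in A_i$.
  If $v$ is not in the skeleton of a node $\mu\in\T_i$, then it is an inner
  vertex of some $B_\eps$, and the corresponding tree edge is undirected.
  Following such edges, we reach a node $\nu\in\T_i$ whose skeleton contains
  $v$. Then $v$ lies on $f_\nu$ and thus on $f$.

  For the last claim, suppose that $A_i$ and $A_j$ lie on $f$. A tree edge on
  the path between $\T_i$ and $\T_j$ belongs to $\T_f$, and it has $A_i$ in one
  side and $A_j$ in the other. The ends of its twin edges split the boundary of
  $f$ into one path in each side. Thus $A_i$ and $A_j$ avoid each other, which
  is excluded for a conflicting pair.
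\end{proof}

\begin{lemma}
  \label{lem:assignment}
  {\sc Face Assignment} with $r\ge1$ sets can be solved in $O(r|B|+r^2)$ time.
\end{lemma}
\begin{proof}
  For each conflicting pair $\{i,j\}$ whose subtrees intersect, fix one node
  $\mu_{ij}$ of the intersection. By Lemma~\ref{lem:subtrees}, we have to embed
  the skeletons and choose an admissible face $f(i,\mu)$ for all $i$ and all
  $\mu\in\T_i$, subject to two conditions.
  \begin{compactenum}[(C1)]
  \item For each edge $\mu\nu$ of $\T_i$, one of $f(i,\mu)$ and $f(i,\nu)$ lies
    to the left and the other to the right of the respective twin edge. (Being
    admissible, both are incident to it.)
  \item For each of the above pairs, $f(i,\mu_{ij})\ne f(j,\mu_{ij})$.
  \end{compactenum}
  We describe the choices at each node $\mu$ by Boolean variables, considering
  only the sets with $\mu\in\T_i$.

  \emph{S-nodes and bonds with two edges.} There are two faces, both
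  admissible. We use one variable for each set.

  \emph{R-nodes.} The two embeddings are mirror images with the same facial
  cycles, and we use one variable to choose between them. Two faces share at
  most a vertex or an edge with its ends. If both were admissible for $A_i$,
  then $A_i$ would be contained in one $B_\eps$. Hence $f(i,\mu)$ is unique. If
  it does not exist, we reject.

  \emph{P-nodes.} A non-polar set contains inner vertices of $B_\eps$ for at
  least two edges $\eps$. If there are more than two, we reject. Otherwise the
  set \emph{links} these two edges. They have to be consecutive, and $f(i,\mu)$
  is the face between them. We reject unless the links form, on the edges of
  $\skel(\mu)$, a Hamiltonian cycle or a disjoint union of paths. Each
  component of this link graph appears in one of two directions, and all
  combinations of directions are possible. We use one variable for each
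  component. Two non-polar sets receive the same face if and only if they link
  the same two edges.

  The polar sets at a P-node $\mu$ occur only in conditions~(C2) at $\mu$. They
  avoid each other, so no two of them conflict. If the link graph is not a
  cycle, every embedding has a face between two unlinked edges, and we put all
  polar sets there. If it is a cycle, the faces correspond to the links,
  whichever direction is chosen. We then check for each polar set that there is
  a link none of whose sets conflicts with it, and reject otherwise. In both
  cases the polar sets impose no condition on the variables.

  At every node, the side of a virtual edge on which $f(i,\mu)$ lies is now
  given by one variable or its negation. Each remaining condition therefore is
  constant, or states that two variables are equal, or states that they differ.
  There are $O(r|B|+r^2)$ conditions, and a graph search solves them in linear
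  time. For each $i$, the subtree $\T_i$, the admissible faces and the links
  are found in $O(|B|)$ time by counting the vertices of $A_i$ in the sides of
  all tree edges. The check for a polar set takes $O(r+|B|)$ time. Finally,
  root $\T$. Two subtrees intersect if and only if the topmost node of one lies
  in the other, so $\mu_{ij}$ can be found in constant time.
\end{proof}

\subsection{Decomposition Along a Block}
\label{sec:decomposition}

Let $B$ be a planar block of the common graph of a connected instance $I$, and
let $X$ be a bridge of $B$. Let $C_X$ be a new common cycle that visits $A(X)$
in the order $\sigma(A(X))$ from Lemma~\ref{lem:order} and has two new vertices
between consecutive attachments. If there is only one attachment, $C_X$ is a
triangle. We define the instance $I_X=X\cup C_X$.

Suppose that all $I_X$ are positive. We define an instance $\mathcal A(B)$ of
{\sc Face Assignment} with one set $A(X)$ for each bridge $X$. If
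$A(X)\cup A(Y)$ lies on a facial cycle of some embedding, we list the pair as
conflicting if and only if $X$ and $Y$ conflict with respect to the order
$\sigma(A(X)\cup A(Y))$. Any other pair can never share a face, and it may be
listed or not.

If $C$ is a facial cycle containing $A(X)$, then $C\cup X$ and $I_X$ differ
only by subdivisions, due to Lemma~\ref{lem:order}. Hence one is positive if
and only if the other is. In particular, Lemma~\ref{lem:face}(ii) shows that
$\mathcal A(B)$ meets the requirement on conflicting pairs.

\begin{lemma}
  \label{lem:decomposition}
  The instance $I$ is positive if and only if all instances $I_X$ are positive
  and $\mathcal A(B)$ has a solution.
\end{lemma}
\begin{proof}
  In a SEFE of $I$, each bridge $X$ lies in a face of $B$ whose boundary $C$
  contains $A(X)$. Thus $C\cup X$ is positive, and so is $I_X$. By
  Lemma~\ref{lem:face}(i), bridges in the same face do not conflict, so we have
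  a solution of $\mathcal A(B)$.

  Conversely, draw $B$ according to a solution of $\mathcal A(B)$. The boundary
  $C$ of a face and the bridges assigned to that face form an instance in which
  $C$ is a block of the common graph and no two bridges conflict. By
  Lemma~\ref{lem:face}(i) it has a one-sided SEFE, which we copy into the face.
\end{proof}

Call a block \emph{settled} if it is a cycle with exactly one bridge. The
decomposition replaces $B$ by settled blocks, and it does not undo earlier
progress.

\begin{lemma}
  \label{lem:settled}
  Every block other than $B$ lies in one bridge of $B$. The blocks of the
  common graph of $I_X$ are $C_X$ and the blocks that lie in $X$. The block
  $C_X$ is settled, and every block in $X$ that is settled in $I$ is settled in
  $I_X$.
\end{lemma}
\begin{proof}
  Two blocks share at most one vertex, and no common path in $X$ joins two
  attachments. This gives the first two claims. The only bridge of $C_X$ is
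  $X$. Let $Z$ be a block in $X$ that is settled in $I$. Since $C_X$ has at
  most one vertex on $Z$, all its edges lie in one bridge of $Z$ in $I_X$. Let
  $e$ be an edge of $X$ not on $Z$. In $I$ there is a walk from $e$ to an edge
  of $B$ that has no inner vertex on $Z$. Its first inner vertex in $B$ is an
  attachment of $X$, and from there we can continue with an edge of $C_X$
  instead. Thus $e$ lies in the same bridge of $Z$ as $C_X$.
\end{proof}

\subsection{Reduced Instances}
\label{sec:reduced}

A connected instance is \emph{reduced} if all blocks of its common graph are
settled. Relative positions play no role in such an instance, because every
common cycle has an empty side.

\begin{lemma}
  \label{lem:reduced}
  {\sc SEFE} can be decided in $O(|I|^2)$ time for a reduced instance $I$.
\end{lemma}
\begin{proof}
  For each common cycle $Z$, delete its edges and join all its vertices by
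  common edges to a new common vertex, its \emph{center}. Let $(F_1,F_2)$ be
  the result. Its common graph is a forest. We claim that $I$ is positive if
  and only if $(F_1,F_2)$ has a SEFE in which the rotation of each center is
  the order of its cycle or the reversal. In a SEFE of $I$, each cycle bounds
  an empty face, in which we can draw its center. Conversely, we can draw each
  edge $vw$ of a cycle with center $z$ closely along the path $vzw$.

  By~(F), we thus look for planar embeddings of $F_1$ and $F_2$ that order the
  common edges in the same way and have the prescribed rotations at the
  centers, up to reversal. We express this as {\sc Synchronized Planarity},
  with the gadget for common vertices from~\cite{BFR23}. Take disjoint copies
  of $F_1$ and $F_2$. The two copies of each center form a Q-constraint, whose
  reference rotations are the order of the cycle and its reversal. For every
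  other vertex $v$ incident to a common edge, add two vertices $\hat v_1$ and
  $\hat v_2$, joined by one edge for each common edge at $v$. Give $\hat v_k$ a
  pendant edge for each edge at $v$ that is exclusive to $F_k$, and add a
  P-constraint between $\hat v_k$ and the copy of $v$ in $F_k$.

  This gadget is embedded planarly if and only if its parallel edges have
  opposite orders at $\hat v_1$ and $\hat v_2$. Hence the solutions correspond
  to the desired pairs of embeddings, with that of $F_2$ mirrored. The
  construction has linear size, and Theorem~\ref{thm:sync} applies after
  isolated vertices are removed.
\end{proof}

\subsection{Overall Running Time}
\label{sec:time}

Putting these lemmas together yields our main result.

\begin{theorem}
  \label{thm:main}
  {\sc Simultaneous Embedding with Fixed Edges} for two graphs with a total of
  $n$ vertices and edges can be decided in $O(n^2)$ time.
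\end{theorem}
\begin{proof}
  Call the blocks of the common graph of the input \emph{original}. We proceed
  recursively. If the current instance $I$ contains no original block, it is
  reduced by Lemma~\ref{lem:settled}, and we apply Lemma~\ref{lem:reduced}.
  Otherwise we pick an original block $B$. We reject if $B$ is not planar, and
  accept if it is planar and has no bridge. In the remaining case we solve all
  instances $I_X$ recursively and reject if one of them is not positive. Then
  we run the merging test on $\Gamma(X)$ and $\Gamma(Y)$ for every two bridges,
  with the pipes ordered by $\sigma(A(X)\cup A(Y))$. If $A(X)\cup A(Y)$ lies on
  some facial cycle, both doubles have realizations, and by
  Theorem~\ref{thm:merging} the test rejects exactly if $X$ and $Y$ conflict.
  We thus obtain $\mathcal A(B)$, which we solve by
  Lemma~\ref{lem:assignment}. The answer is correct by
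  Lemma~\ref{lem:decomposition}. Each original block is picked at most once, so
  there are $O(n)$ decomposition steps.

  \emph{Size of the instances.} Define
  $\omega(I)=\sum_{v\in V(I)}\max\{0,\deg(v)-2\}$, which is $O(n)$ for the
  input. An attachment $v$ of $X$ contributes $\deg_X(v)$ to $\omega(I_X)$. It
  contributes at least $\sum_X\deg_X(v)$ to $\omega(I)$, as it has at least two
  edges in $B$. Therefore
  \begin{equation}
    \label{eq:weight}
    d(X)\le\omega(I_X)\qquad\text{and}\qquad\sum_X\omega(I_X)\le\omega(I).
  \end{equation}
  Consider the collection of instances that results from any sequence of
  decomposition steps. It contains each edge of the input at most once, and all
  other edges lie on new cycles. Every third vertex of a new cycle is a copy of
  an attachment, and such a copy always has degree at least~$3$. If it lies on
  $j$ new cycles, its degree is at least $\max\{3,2j\}\ge j+2$.
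  By~\eqref{eq:weight}, the new cycles have total length $O(n)$. Hence the
  collection has total size $O(n)$. In particular, all applications of
  Lemma~\ref{lem:reduced} together take $O(n^2)$ time.

  \emph{Time per step.} Consider a block $B$ with $r$ bridges.
  By~\eqref{eq:weight} we have $r=O(n)$. In $O(n+|B|^2)$ time we apply the
  preprocessing of Lemma~\ref{lem:order}, find the bridges, sort their
  attachments, build the instances $I_X$, and normalize each double. The last
  operation does not depend on the order of the pipes, and it leaves a graph
  with $d(X)$ edges. For two bridges with $d(X)\ge d(Y)$, we compute the order
  of the pipes in $O(d(X))$ time and use $\Gamma(X)$ as the first member. By
  Theorem~\ref{thm:merging}, the test takes $O(d(X)\,d(Y))$ time. As
  $d(X)\ge1$ for all bridges, the whole step, including {\sc Face Assignment},
  takes time
  \[
    O\Bigl(n|B|+\sum_{X\ne Y}d(X)\,d(Y)\Bigr).
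  \]
  The original blocks are edge-disjoint, so the first term sums to $O(n^2)$.
  For the second, \eqref{eq:weight} gives
  \[
    \sum_{X\ne Y}d(X)\,d(Y)\le\omega(I)^2-\sum_X\omega(I_X)^2,
  \]
  which telescopes over the recursion to $O(n^2)$.
\end{proof}

Any improvement of this running time would carry over to
Theorem~\ref{thm:sync}, by the following simple reduction.

\begin{lemma}
  \label{lem:converse}
  {\sc Synchronized Planarity} reduces to {\sc SEFE} in linear time.
\end{lemma}
\begin{proof}
  Obtain $G_1$ by subdividing each edge twice. The original vertices with their
  incident edges form disjoint stars, which we take as the common graph. For
  each P-constraint, $G_2$ joins corresponding leaves of the two stars by
  exclusive paths. For each Q-constraint, draw its stars with at least three
  leaves according to their reference rotations, extend this drawing to a
  simple triangulation, and add the new edges to $G_2$ as exclusive paths. A
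  triangulation has only one embedding up to reflection. Thus the rotations of
  the stars that occur in planar embeddings of $G_2$ are exactly those that
  satisfy the constraints, and the claim follows from~(F).
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have shown that {\sc SEFE} for two graphs can be decided in quadratic time.
Together with the hardness for three graphs~\cite{GJP06}, this settles for each
number of graphs whether the problem is polynomial or $\mathcal{NP}$-complete.
The proof reduces an arbitrary instance to instances of total linear size in
which only edge orderings matter. The reduction rests on the fact that
obstructions to placing bridges in the same face always involve just two of
them. It uses that there are only two graphs when a face is doubled, since each
common edge at the boundary then runs through a single pipe between two disks.

\paragraph{Open problems.}
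We have proved the time bound for the decision problem only. The proofs
describe how to assemble a SEFE, but we have not analyzed the time this takes.
We also do not know whether quadratic time is optimal, and we have not improved
the quadratic bounds for {\sc Synchronized Planarity} or for 2-fixed instances
of {\sc Simultaneous PQ-Ordering}. By Lemma~\ref{lem:converse}, a faster
algorithm for {\sc SEFE} requires a faster one for {\sc Synchronized
Planarity}. Is the converse true as well? With our approach, this would mean
assigning bridges to faces without listing all conflicting pairs.

\begin{thebibliography}{CDPP09}

\bibitem[AD16]{AD16}
P.~Angelini and G.~Da Lozzo, \emph{SEFE = C-planarity?}, Comput. J.
\textbf{59} (2016).

\bibitem[ADF$^+$12]{ADF12}
P.~Angelini, G.~Di Battista, F.~Frati, M.~Patrignani, and I.~Rutter,
\emph{Testing the simultaneous embeddability of two graphs whose intersection
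is a biconnected or a connected graph}, J. Discrete Algorithms \textbf{14}
(2012).

\bibitem[AFT19]{AFT19}
H.~A. Akitaya, R.~Fulek, and C.~D. T\'oth, \emph{Recognizing weak embeddings of
graphs}, ACM Trans. Algorithms \textbf{15} (2019), arXiv:1709.09209.

\bibitem[AP61]{AP61}
L.~Auslander and S.~V. Parter, \emph{On imbedding graphs in the sphere},
J. Math. Mech. \textbf{10} (1961).

\bibitem[BFR23]{BFR23}
T.~Bl\"asius, S.~D. Fink, and I.~Rutter, \emph{Synchronized planarity with
applications to constrained planarity problems}, ACM Trans. Algorithms
\textbf{19} (2023), arXiv:2007.15362.

\bibitem[BKR18]{BKR18}
T.~Bl\"asius, A.~Karrer, and I.~Rutter, \emph{Simultaneous embedding: Edge
orderings, relative positions, cutvertices}, Algorithmica \textbf{80} (2018),
arXiv:1506.05715.

\bibitem[BR15]{BR15}
T.~Bl\"asius and I.~Rutter, \emph{Disconnectivity and relative positions in
simultaneous embeddings}, Comput. Geom. \textbf{48} (2015), arXiv:1204.2903.

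\bibitem[BR16]{BR16}
T.~Bl\"asius and I.~Rutter, \emph{Simultaneous PQ-ordering with applications to
constrained embedding problems}, ACM Trans. Algorithms \textbf{12} (2016),
arXiv:1112.0245.

\bibitem[CDPP09]{CDPP09}
P.~F. Cortese, G.~Di Battista, M.~Patrignani, and M.~Pizzonia, \emph{On
embedding a cycle in a plane graph}, Discrete Math. \textbf{309} (2009).

\bibitem[DFF$^+$26]{DFF26}
T.~Depian, S.~D. Fink, A.~Firbas, R.~Ganian, M.~Pfretzschner, and I.~Rutter,
\emph{Ramsey meets simultaneous planarity: Vertex integrity and pathwidth},
2026, arXiv:2610.16392.

\bibitem[DT96]{DT96}
G.~Di Battista and R.~Tamassia, \emph{On-line planarity testing}, SIAM J.
Comput. \textbf{25} (1996).

\bibitem[ET76]{ET76}
S.~Even and R.~E. Tarjan, \emph{Computing an $st$-numbering}, Theoret. Comput.
Sci. \textbf{2} (1976).

\bibitem[FK18]{FK18}
R.~Fulek and J.~Kyn\v{c}l, \emph{Hanani--Tutte for approximating maps of
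graphs}, Proc. SoCG 2018, arXiv:1705.05243.

\bibitem[FT22]{FT22}
R.~Fulek and C.~D. T\'oth, \emph{Atomic embeddability, clustered planarity, and
thickenability}, J. ACM \textbf{69} (2022).

\bibitem[GJP$^+$06]{GJP06}
E.~Gassner, M.~J\"unger, M.~Percan, M.~Schaefer, and M.~Schulz,
\emph{Simultaneous graph embeddings with fixed edges}, Proc. WG 2006.

\bibitem[GM01]{GM01}
C.~Gutwenger and P.~Mutzel, \emph{A linear time implementation of SPQR-trees},
Proc. GD 2000, Springer, 2001.

\bibitem[HJL13]{HJL13}
B.~Haeupler, K.~R. Jampani, and A.~Lubiw, \emph{Testing simultaneous planarity
when the common graph is 2-connected}, J. Graph Algorithms Appl. \textbf{17}
(2013).

\bibitem[HT74]{HT74}
J.~Hopcroft and R.~E. Tarjan, \emph{Efficient planarity testing}, J. ACM
\textbf{21} (1974).

\bibitem[JS09]{JS09}
M.~J\"unger and M.~Schulz, \emph{Intersection graphs in simultaneous embedding
with fixed edges}, J. Graph Algorithms Appl. \textbf{13} (2009).

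\bibitem[Min94]{Min94}
P.~Minc, \emph{On simplicial maps and chainable continua}, Topology Appl.
\textbf{57} (1994).

\bibitem[Sch13]{Sch13}
M.~Schaefer, \emph{Toward a theory of planarity: Hanani--Tutte and planarity
variants}, J. Graph Algorithms Appl. \textbf{17} (2013).

\bibitem[Sko03]{Sko03}
M.~Skopenkov, \emph{On approximability by embeddings of cycles in the plane},
Topology Appl. \textbf{134} (2003).

\bibitem[TT86]{TT86}
R.~Tamassia and I.~G. Tollis, \emph{A unified approach to visibility
representations of planar graphs}, Discrete Comput. Geom. \textbf{1} (1986).

\end{thebibliography}

\end{document}
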